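# Khovanov–Rozansky stable homotopy types for all links

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $N\ge2$ and every oriented link colored by exterior powers, we construct finite spectra whose stable homotopy types are link invariants and whose integral cohomology is $\mathfrak{sl}_N$ Khovanov–Rozansky homology. The main step is a lift of singular Soergel bimodules of type A to the sphere spectrum.

## 1. Introduction

Lipshitz and Sarkar [LS] refined Khovanov homology to a stable homotopy type. Lawson, Lipshitz and Sarkar [LLS] described it as the total cofiber of a coherent cube of wedges of spheres. For the $\mathfrak{sl}_N$ homology $\mathrm{KhR}_N$ of [KR] with $N\ge3$, the best results I know are the following.

* Jones, Lobb and Schütz [JLS] attach a spectrum to a *matched diagram* and identify its complex cohomology. They leave independence of the diagram open, and ask for a construction for all links. Not every knot has a matched diagram [DS].
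* Hu, Kriz and Somberg [HKS] construct an $\mathfrak{sl}_N$ homotopy type under a large prime hypothesis.
* Kitchloo [Ki] constructs filtered equivariant spectra. Link homology appears there as a page of a spectral sequence.
* Dranowski, Guo, Lauda and Manion [DGLM] propose lifting higher representation theory to spectra, and give evidence for $N=2$.

We remove the restrictions on the diagram and on the prime, and we allow colors. Integral $\mathrm{KhR}_N$ means the foam theory of Queffelec and Rose [QR].

**Theorem A.** *Let $N\ge2$. To each oriented link $L$, with components colored by representations $\Lambda^a$ for $0<a<N$, we associate a finite spectrum $\mathcal X_N(L)=\bigvee_j\mathcal X_N^j(L)$ with the following properties.*

1. *The stable homotopy type of $\mathcal X^j_N(L)$ is an isotopy invariant.*
2. *$H^i(\mathcal X_N^j(L);\mathbb Z)\cong \mathrm{KhR}_N^{i,j}(L;\mathbb Z)$.*
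3. *$\mathcal X_N(L\sqcup L')\simeq\mathcal X_N(L)\wedge\mathcal X_N(L')$ as graded spectra.*
4. *For any diagram of an uncolored link, drawn with all crossings upward, the Khovanov–Rozansky cube of resolutions is the cohomology of a homotopy coherent cube of finite wedges of $0$-spheres. Its total cofiber is $\mathcal X_N(L)$, up to the usual shifts.*
5. *For every $N\ge2$ and $k\ge1$, there is an uncolored link on whose spectrum $\mathrm{Sq}^k$ acts nontrivially. For $N\ge4$ it can be chosen non-split.*

By (5), these spectra are not in general wedges of Moore spectra. I do **not** prove that $\mathcal X_2$ is the Lipshitz–Sarkar spectrum, or that $\mathcal X_N$ agrees with the spectrum of [JLS] on matched diagrams.

The construction rests on two lifting theorems. Call a spectrum *free* if it is a wedge of copies of the sphere spectrum $\mathbb S$.

For a composition $\lambda$ of $n$, put $R_\lambda=\mathbb Z[x_1,\dots,x_n]^{\mathfrak S_\lambda}$. A *web* $\gamma$ from $\mu$ to $\lambda$ is a sequence of compositions $\mu=\lambda^0,\dots,\lambda^r=\lambda$ in which each step is a refinement (a *split*) or a coarsening (a *merge*). Starting from $R_\mu$, extend scalars at each split and restrict scalars at each merge. This gives a graded $(R_\lambda,R_\mu)$-bimodule $M_\gamma$. For fixed $\mu$, let $\mathrm{SB}_\lambda$ be the category of finite sums of shifts of these bimodules.

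**Theorem B.** *The diagram $\lambda\mapsto\mathrm{SB}_\lambda$, with the split functors, is the diagram of homotopy categories of a coherent diagram $\lambda\mapsto\mathcal H_\lambda$ of additive $\infty$-categories with free mapping spectra.*

Let $B_n\subset GL_n$ be the group scheme of upper triangular matrices over $\mathbb Z$. Write $\mathrm{Rep}(G)$ for the bounded derived category of finitely generated $G$-modules.

**Theorem C.** *There are stable monoidal $\infty$-categories $\mathcal R_n$, with finite mapping spectra and generated by invertible objects lifting the characters, such that $\mathcal R_n\otimes\mathbb Z\simeq\mathrm{Rep}(B_n)$ monoidally. There are monoidal functors $\mathcal R_{n'}\otimes\mathcal R_{n''}\to\mathcal R_{n'+n''}$ lifting inflation along $B_{n'+n''}\to B_{n'}\times B_{n''}$.*

Section 3 realizes the Schur algebras of $B_n$ by constructible sheaves, which make sense with coefficients in $\mathbb S$. Section 4 uses this to lift coherent sheaves on the Grothendieck–Springer stacks, and finds Soergel bimodules among them. Sections 5–7 prove Theorem A.

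The Ext calculation in Section 3 follows the usual method of Springer theory; compare [MM]. The passage from coherent sheaves to Soergel bimodules uses the Kostant section, as in [MR]. Cautis and Kamnitzer [CK] introduced the coherent-sheaf approach to $\mathfrak{sl}_N$ link homology.

## 2. Lifting from $\mathbb Z$ to $\mathbb S$

Categories are $\infty$-categories, and small stable categories are idempotent complete. We write $\mathrm{Hom}$ for the mapping spectrum and $\mathrm{Ext}^i=\pi_{-i}\mathrm{Hom}$. "Bounded below" is meant homologically.

The *reduction* of a category or object is its base change to $\mathbb Z$, written with a subscript. In a small stable category, $\mathrm{Hom}(M_{\mathbb Z},M'_{\mathbb Z})=\mathrm{Hom}(M,M')\otimes\mathbb Z$. We often use the Hurewicz theorem: homology detects equivalences of bounded below spectra.

**Lemma 2.1.** *Let $\mathcal D$ be the category of modules over a connective ring spectrum, possibly with many objects, or of sheaves of spectra on the quotient stack of a manifold by a Lie group. Consider only bounded below objects.*

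*(a) If $\mathrm{Ext}^{>0}(M_{\mathbb Z},M'_{\mathbb Z})=0$, then $\mathrm{Hom}(M,M')$ is connective, with $\pi_0=\mathrm{Ext}^0(M_{\mathbb Z},M'_{\mathbb Z})$. If this group is free and the negative Ext groups also vanish, then $\mathrm{Hom}(M,M')$ is free.*

*(b) A $\mathbb Z$-module $E$ in $\mathcal D$ with $\mathrm{Ext}^{>0}(E,E)=0$ is the reduction of an object of $\mathcal D$, unique up to equivalence.*

*Proof.* The standard $t$-structure on $\mathcal D$ is left complete, so $M'=\lim_k M'\otimes\tau_{\le k}\mathbb S$. Hence $\mathrm{Hom}(M,M')$ is the limit of a tower with layers
$$\Sigma^k\mathrm{Hom}(M_{\mathbb Z},M'_{\mathbb Z})\otimes_{\mathbb Z}\pi_k\mathbb S .$$
This gives the first assertion of (a). For the second, a basis of $\pi_0$ defines a map from a free spectrum which is an equivalence on all layers.

For (b), lift successively along the square-zero extensions $\tau_{\le k}\mathbb S\to\tau_{\le k-1}\mathbb S$ ([HA, §7.4.1], [SAG, §16.2]). The obstruction lies in $\mathrm{Ext}^{k+2}(E,E\otimes\pi_k\mathbb S)=0$. The limit of these lifts reduces to $E$. Uniqueness follows from (a). ∎

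We apply this to two kinds of small categories.

**Additive categories.** For an additive category $\mathcal A$, let $\mathrm{Perf}(\mathcal A)$ be its category of perfect modules. Base change to the homotopy category gives the weight complex functor
$$t:\mathrm{Perf}(\mathcal A)\to\mathrm{Perf}(h\mathcal A).$$
Its target is the idempotent completion of $K^b(h\mathcal A)$. It commutes with additive functors and with natural transformations between them. We use these standard facts about connective rings ([HA, §7.2], [SAG, §2.7.3]):

* $t$ is conservative;
* if $t(M)\cong A$ with $A\in\mathcal A$, then $M\simeq A$;
* a bounded below module whose base change to $h\mathcal A$ is perfect is itself perfect.

In particular, Lemma 2.1 lifts perfect objects to perfect objects. The functor $t$ factors through $\mathrm{Perf}(\mathcal A)_{\mathbb Z}$, where the same facts hold.

**Finitary categories.** Call a small stable category *finitary* if it has finite mapping spectra and is generated by a possibly infinite exceptional collection. The latter means a totally ordered family with $\mathrm{Hom}(E_i,E_i)=\mathbb S$ and $\mathrm{Hom}(E_i,E_j)=0$ for $i>j$.

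After shifting its members, any finite subcollection has connective mapping spectra. So Lemma 2.1 holds in a finitary category.

Moreover, suppose $M_{\mathbb Z}$ is generated by the reduction of some finite exceptional collection. Then $M$ is generated by that collection, since the component of $M$ orthogonal to it has zero reduction.

## 3. Proof of Theorem C

### 3.1. Springer sheaves

For $U\subset\mathbb C$ open, let $\mathfrak M(U)$ be the topological stack of triples $(V,\xi,v)$. Here $V$ is a finite-dimensional complex vector space, $\xi$ is an endomorphism with eigenvalues in $U$, and $v\in V$. Generalized eigenspaces give
$$\mathfrak M(U\sqcup U')=\mathfrak M(U)\times\mathfrak M(U').$$

Fix $n$. A *rectangle* is a product $U=J\times I$ of open intervals, possibly unbounded, where the real interval $J$ has no integer endpoint.

A *label* is a type $i\in\{1,\dots,n\}$ together with a mark, $+$ or $-$. A *list* $a$ is a sequence of labels $a_s$, of types $i_s$, with sizes $d_s\ge0$. We require the labels marked $+$ to come first.

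Let $F_a\to\mathfrak M(U)$ parametrize $\xi$-stable flags $V_\bullet$ with $\dim V_s/V_{s-1}=d_s$ and $v\in V_g$, where $g$ is the number of labels marked $+$. The stack $F_a$ is smooth, and the map is proper. Let $F_a^{\le}$ be the locus where, for every $s$, the eigenvalues on $V_s/V_{s-1}$ have real part $\le i_s$. Define $F_a^<$ by strict inequalities. Put
$$S_a=\text{the direct image of }\mathbb Z_{F_a^\le}\text{ on }\mathfrak M(U).$$

Adding real scalars to the diagonal blocks of $\xi$ shows that $(F_a^\le,F_a^<)$ is locally a product of a space with a closed orthant and its interior. Thus $S_a$ is also the derived direct image of $\mathbb Z_{F_a^<}$. Base change and Poincaré duality give
$$\mathrm{Ext}^*(S_a,S_b)=H^{BM}_{2\dim F_b-*}(F_a^\le\times_{\mathfrak M}F_b^<).\tag{3.1}$$

Put $J_{ij}=J\cap(-\infty,i]\cap(-\infty,j)$. Call $(i,j)$ *allowed* if this interval is nonempty and open. For $J=\mathbb R$ this means $i\ge j$. Let $\mathfrak b_J$ be the ring spanned by the matrix units $e_i\mapsto e_j$ for allowed $(i,j)$.

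When $\dim V=1$, the $S_a$ form a graded category $\mathcal A$ whose objects are labels. The marks $+$ and $-$ correspond to the constant sheaf and the skyscraper at $0$ on $[\mathbb C/\mathbb C^*]$. A morphism space is zero unless the pair of types is allowed. In that case it is free of rank one over $H^*(B\mathbb C^*)=\mathbb Z[y]$. For a fixed type, both composites of the generators between the two marks equal $y$.

**Lemma 3.1.** *For lists $a,b$ of total size $d$,*
$$\mathrm{Ext}^*(S_a,S_b)=\Big(\bigoplus_{f,g}\ \bigotimes_{r=1}^d\mathcal A(a_{f(r)},b_{g(r)})\Big)^{\mathfrak S_d}.$$
*Here $f$ and $g$ run over maps from $\{1,\dots,d\}$ to the entries of $a$ and $b$, with fibers of the prescribed sizes. The identification respects composition and restriction to disjoint unions of subrectangles.*

*Proof.* Choose $d$ disjoint strips $J\times I_r$, and restrict to the locus with one eigenvalue in each. There $S_a$ becomes $\bigoplus_f\boxtimes_rS_{a_{f(r)}}$. This defines a map to the displayed direct sum, compatible with composition.

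Stratify the fiber product in (3.1) by the relative position $c=(c_{st})$ of the two flags. Up to affine bundles and unipotent groups, a stratum is
$$\prod_{s,t}\big[\{\xi\in\mathfrak{gl}_{c_{st}}:\ \mathrm{spec}\,\xi\subset J_{i_si_t}\times I\}/GL_{c_{st}}\big].$$
Suppose $c_{st}>0$ and the interval is half-open. Translation by real scalars fibers that factor in half-open intervals, so its Borel–Moore homology vanishes.

If all pairs occurring in $c$ are allowed, each factor is smooth and contracts equivariantly to a scalar. The stratum then contributes an even shift of $H^*(\prod BGL_{c_{st}})$. So the long exact sequences of the stratification break into short ones.

On each such stratum our map is
$$H^*\Big(\prod BGL_{c_{st}}\Big)\to\bigoplus_{(f,g)\text{ of relative position }c}\mathbb Z[y_1,\dots,y_d].$$
This is an isomorphism onto the invariants.

It remains to see that the whole image consists of invariants. Over the regular semisimple locus, $c$ is locally constant. For allowed $c$, the corresponding part of the fiber product is smooth, and a class restricts there to a cohomology class. Its $(f,g)$-component is its value at a point, in the cohomology of the classifying space of the diagonal torus. The space of ordered eigenvalues is a product of rectangles with diagonals removed, so it is connected. Parallel transport proves invariance.

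The same argument shows that the components can be computed at any regular semisimple point. This proves compatibility with restriction. ∎

### 3.2. Removing the variable $y$

Write $\Gamma^dG=(G^{\otimes d})^{\mathfrak S_d}$. Regard $b\in\mathbb N^n$ as the list with labels $(1,+),\dots,(n,+)$ and sizes $b_1,\dots,b_n$.

**Lemma 3.2.** *There are bounded complexes $E_b$ on $\mathfrak M(J\times I)$, for $b\in\mathbb N^n$, with*
$$\bigoplus_{|a|=|b|=d}\mathrm{Ext}^*(E_a,E_b)=\Gamma^d(\mathfrak b_J),$$
*concentrated in degree $0$. On a disjoint union of subrectangles $J_r\times I_r$, the complex $E_b$ restricts to $\bigoplus_{\sum b^r=b}\boxtimes_rE_{b^r}$. On morphisms, restriction is $\Gamma^d$ of the natural map $\mathfrak b_J\to\prod_r\mathfrak b_{J_r}$. These identifications are transitive.*

*Proof.* For a complex $M$, let $H(M)$ be the graded module $a\mapsto\mathrm{Ext}^*(S_a,M)$. Call a list *negative* if it has an entry of nonzero size marked $-$.

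Right $\mathcal A$-modules $G_t$ with free values define a module $\bigotimes_t\Gamma^{d_t}G_t$. Its value on $a$ is the part of $\bigotimes_t\Gamma^{d_t}(\bigoplus_sG_t(a_s))$ whose multidegree is given by the sizes of $a$. Lemma 3.1 says that the modules $H(S_c)$ are exactly those obtained from representable $G_t$.

Let $P_i$ and $Q_i$ be represented by $(i,+)$ and $(i,-)$, with $Q_i$ shifted so that the generator $Q_i\to P_i$ has degree zero. This map is an isomorphism on labels marked $-$, and is multiplication by $y$ on labels marked $+$. Its cokernel $\bar P_i$ is therefore $\mathbb Z$ on $(j,+)$ when $(j,i)$ is allowed, and zero on all other labels.

On each label the inclusion splits over $\mathbb Z$, so $\Gamma(P_i)$ is free over $\Gamma(Q_i)$. This gives the bar resolution
$$\cdots\to\Gamma(P_i)\otimes\Gamma^{>0}(Q_i)^{\otimes2}\to\Gamma(P_i)\otimes\Gamma^{>0}(Q_i)\to\Gamma(P_i)\to\Gamma(\bar P_i)\to0.\tag{3.2}$$
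Take polynomial degree $b_i$ and tensor over $i$. We obtain a finite resolution of $\bigotimes_i\Gamma^{b_i}\bar P_i$. Its zeroth term is $H(S_b)$, and its higher terms are sums of shifts of modules represented by negative lists.

On negative lists the resolved module vanishes. So on the subcategory of negative lists, the higher terms form a projective resolution of $H(S_b)$. Realize this resolution by attaching cells. We get $K_b$, finitely built from the $S_c$ with $c$ negative, and a map $K_b\to S_b$ inducing an isomorphism on $H$ at every negative list.

Let $E_b$ be the cone. The spectral sequence of its cell filtration has the full resolution as its first page. Hence $H(E_b)=\bigotimes_i\Gamma^{b_i}\bar P_i$. Since $\mathrm{Hom}(K_a,E_b)=0$, we have $\mathrm{Ext}^*(E_a,E_b)=\mathrm{Ext}^*(S_a,E_b)$. This gives the stated algebra, as a quotient of the algebra in Lemma 3.1.

Now restrict to subrectangles $U_r$. By Lemma 3.1, the restricted cell filtration has as its first page the resolution formed from $\bigoplus_rQ_i|_{U_r}\to\bigoplus_rP_i|_{U_r}$. So the restriction of $E_b$ is right orthogonal to all external products with a negative factor. The restriction of $K_b$ is built from such products.

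Thus the restriction of $E_b$ is the orthogonal projection of the restriction $\bigoplus\boxtimes_r S_{b^r}$ of $S_b$. That projection is $\bigoplus\boxtimes_rE_{b^r}$. Uniqueness and functoriality of the projection give the remaining claims. ∎

### 3.3. Passing to the sphere

Let $U$ be a finite disjoint union of rectangles. Let $\mathcal P(U)$ consist of the bounded below sheaves of spectra on $\mathfrak M(U)$ whose reductions are finite sums of external products of the $E_b$. By Lemma 2.1, its mapping spectra are free, and its homotopy category is the integral category just computed.

Restriction of sheaves preserves these categories. External product gives equivalences
$$\mathrm{Perf}\,\mathcal P(U)\otimes\mathrm{Perf}\,\mathcal P(U')\simeq\mathrm{Perf}\,\mathcal P(U\sqcup U'),$$
as one checks on $\pi_0$ of the mapping spectra between generators.

The category of additive functors $\mathcal P(U)\to\mathrm{Sp}$ is therefore covariant in $U$, and takes disjoint unions to tensor products. For fixed $J$, inclusions of intervals $I$ induce equivalences. A locally constant factorization algebra on $\mathbb R$ is an associative algebra [HA, Theorem 5.4.5.9], so we obtain a monoidal category $\mathrm{Mod}_J$. By Lemma 3.2, its reduction is the derived category of modules over the algebras $\Gamma^d(\mathfrak b_J)$, with the usual tensor product.

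For $J=\mathbb R$, these modules are the polynomial representations of $B_n$. Let $\mathcal R_n^+\subset\mathrm{Mod}_{\mathbb R}$ consist of the modules whose values on the $E_a$ are finite and almost all zero. The $E_a$ form an exceptional collection. Hence $\mathcal R_n^+$ is the category of compact objects, and it is generated by the modules $L^a$ with value $\mathbb S$ at $E_a$ and zero elsewhere. We have $L^a\otimes L^b\simeq L^{a+b}$.

Define $\mathcal R_n$ by universally inverting $\delta=L^{(1,\dots,1)}$ in the monoidal category $\mathcal R_n^+$. To compute it, form the left module category
$$\mathcal M=\mathrm{colim}\big(\mathcal R_n^+\xrightarrow{\otimes\delta}\mathcal R_n^+\xrightarrow{\otimes\delta}\cdots\big).$$
Its reduction is $\mathrm{Rep}(B_n)$. Indeed, $\mathcal O(B_n)=\bigcup_k\det^{-k}\mathcal O(\mathfrak b_{\mathbb R})$, and cobar complexes commute with this union.

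The normalized cobar complex for $\mathrm{Hom}(L^a\delta^k,L^b\delta^k)\otimes\mathbb Z$ has length bounded by the height of $b-a$, independently of $k$. So the mapping spectra of $\mathcal M$ are bounded below. They are then finite, since their homology is finitely generated.

Left multiplication by $\delta$ on $\mathcal M$ is fully faithful by Hurewicz. It permutes the generators, so it is an equivalence. If $\delta$ acts invertibly on a module category $\mathcal N$, then
$$\mathrm{Fun}_{\mathcal R_n^+}(\mathcal M,\mathcal N)=\lim(\mathcal N\xleftarrow{\delta}\mathcal N\xleftarrow{\delta}\cdots)=\mathcal N.$$
Thus $\mathcal M$ and $\mathcal R_n$ have the same universal property as module categories, and $\mathcal R_n\simeq\mathcal M$. It is finitary, with exceptional collection $(L^a)_{a\in\mathbb Z^n}$.

Finally, let $n=n'+n''$, $J'=(-\infty,n'+\frac12)$ and $J''=(n'+\frac12,\infty)$. The inclusion $J'\sqcup J''\subset\mathbb R$ gives a monoidal functor $\mathrm{Mod}_{J'}\otimes\mathrm{Mod}_{J''}\to\mathrm{Mod}_{\mathbb R}$.

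Translation and restriction identify $\mathrm{Mod}_{J''}$ with the category for $n''$. On $J'$, there are no morphisms from the $E_a$ with $a\in\mathbb N^{n'}$ to the other $E_b$. So the modules in $\mathrm{Mod}_{J'}$ supported on $\mathbb N^{n'}$ form, monoidally, the category for $n'$. We obtain $\mathcal R^+_{n'}\otimes\mathcal R^+_{n''}\to\mathcal R_n^+$, which lifts inflation. It extends to the localizations, proving Theorem C. ∎

## 4. Proof of Theorem B

Let $P_\lambda\supset B=B_n$ be the standard parabolic subgroup, with Lie algebra $\mathfrak p_\lambda$. Put
$$\mathfrak X_\lambda=[\mathfrak p_\lambda/(P_\lambda\times\mathbb G_m)],$$
where $\mathbb G_m$ acts by scaling. Write $\langle1\rangle$ for the shift of polynomial degree. If $\nu$ refines $\lambda$, there is a projective map $\pi:\mathfrak X_\nu\to\mathfrak X_\lambda$.

### 4.1. Lifting coherent sheaves

We use the following facts, valid over $\mathbb Z$ [J, II.4 and Chapters A, B].

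* Restriction $\mathrm{Rep}(P_\lambda)\to\mathrm{Rep}(B)$ is fully faithful, by Kempf vanishing.
* The induced modules $\nabla(\alpha)$ of the Levi subgroup form an exceptional collection generating $\mathrm{Rep}(P_\lambda)$.
* Under translation, $\mathcal O(GL_a)/\mathcal O(\mathfrak{gl}_a)$ has a good filtration with non-polynomial highest weights. So all Ext groups from polynomial modules to it vanish.
* Under conjugation, $R\Gamma(GL_a,\mathcal O(\mathfrak{gl}_a))=\mathbb Z[x_1,\dots,x_a]^{\mathfrak S_a}$.

**Lemma 4.1.** *Let $P=P_\lambda$ act by right translation. If $b$ is a polynomial $P$-module, then $\mathrm{Hom}_P(b,\mathcal O(\mathfrak p))\simeq\mathrm{Hom}_P(b,\mathcal O(P))$.*

*Proof.* Write $P=(GL(V_1)\times P')\ltimes U_1$, with $U_1=\mathrm{Hom}(V/V_1,V_1)$. Let $\delta_1$ be the determinant of the first block.

As a $GL(V_1)$-module, $\mathcal O(\mathfrak p)[\delta_1^{-1}]/\mathcal O(\mathfrak p)$ is a sum of copies of $\mathcal O(GL(V_1))/\mathcal O(\mathrm{End}\,V_1)$. Compute $U_1$-cohomology by the cobar complex. Both $b^\vee$ and $\mathcal O(U_1)$ are built from duals of polynomial $GL(V_1)$-modules. Hence $\mathrm{Hom}_P(b,-)$ vanishes on this quotient.

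Now $\mathcal O(\mathfrak p)[\delta_1^{-1}]=\mathrm{Ind}_{P'}^P\mathcal O(\mathfrak p')$ and $\mathcal O(P)=\mathrm{Ind}_{P'}^P\mathcal O(P')$. Shapiro's lemma and induction on the number of blocks finish the proof. ∎

**Proposition 4.2.** *The diagram $\lambda\mapsto\mathrm{Perf}(\mathfrak X_\lambda)$, with the functors $\pi^*$ and the shift $\langle1\rangle$, is the reduction of a diagram of finitary categories $\mathcal C_\lambda$. There are natural functors $\boxtimes:\mathcal C_\lambda\otimes\mathcal C_{\lambda'}\to\mathcal C_{\lambda\lambda'}$ lifting pullback along the projection to the two diagonal blocks.*

*Proof.* Let $\mathcal R_\lambda\subset\mathcal R=\mathcal R_n$ consist of the objects with reduction in $\mathrm{Rep}(P_\lambda)$. Let $\mathcal R_\lambda^+$ consist of those whose weights also lie in $\mathbb N^n$. Both are monoidal subcategories, and $\mathcal R_\lambda$ is closed under duals. By Section 2, they are generated by lifts of the appropriate $\nabla(\alpha)$, so they have the expected reductions.

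The monoidal category $\mathcal E=\mathrm{Ind}(\mathcal R\otimes\mathcal R^{\mathrm{rev}})$ acts on $\mathrm{Ind}\,\mathcal R$ by left and right multiplication. Let $O\in\mathrm{Alg}(\mathcal E)$ be the internal endomorphism algebra of the unit [HA, §4.7.1]. Thus
$$\mathrm{Hom}(a\boxtimes b,O)=\mathrm{Hom}(a\otimes b,1).$$
Let $O_\lambda$ be its image under the right adjoint to the monoidal inclusion
$$\mathcal E_\lambda=\mathrm{Ind}\big(\mathcal R_\lambda\otimes(\mathcal R_\lambda^+)^{\mathrm{rev}}\big)\subset\mathcal E.$$
It is the terminal algebra in $\mathcal E_\lambda$ with a map to $O$. The subcategories $\mathcal E_\lambda$ are nested, so the $O_\lambda$ form a coherent diagram of algebras.

These right adjoints preserve colimits, so they commute with reduction. Frobenius reciprocity gives $O_{\mathbb Z}=\mathcal O(B)$. Full faithfulness of restriction and Lemma 4.1 then give $(O_\lambda)_{\mathbb Z}=\mathcal O(\mathfrak p_\lambda)$, as algebras.

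The category $\mathcal R$ is graded by the degree of the central character. The part of $O_\lambda$ with $\deg b=d$ is compact. Indeed, its value on each such $b$ is a dual of $b$, and these $b$ are generated by a finite exceptional collection.

Let $\mathcal E_\lambda$ act on graded objects of $\mathrm{Ind}\,\mathcal R_\lambda$ by
$$(a\boxtimes b)\cdot M=a\otimes M\otimes b\,\langle\deg b\rangle.$$
Define $\mathcal C_\lambda$ to be the category of compact $O_\lambda$-modules, with extension of scalars as transition functors. After reduction these are graded $\mathcal O(\mathfrak p_\lambda)$-modules, equivariant for conjugation, as required. The free modules on the $\nabla(\alpha)\langle j\rangle$ form a generating exceptional collection with finite mapping spectra.

The product functor of Theorem C respects the subcategories $\mathcal R_\lambda$ and $\mathcal R_\lambda^+$. Terminality gives natural algebra maps $O_\lambda\boxtimes O_{\lambda'}\to O_{\lambda\lambda'}$. Extension of scalars along them defines $\boxtimes$. ∎

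### 4.2. Soergel bimodules as coherent sheaves

We now compute over $\mathbb Z$. Fix $\mu$ and a character $\chi$ of $P_\mu$ whose exponents strictly decrease from block to block. Let $W=\mathcal O\otimes\chi$ on $\mathfrak X_\mu$. A web $\gamma$ defines a functor $F_\gamma$, using $\pi^*$ for splits and $\pi_*$ for merges.

The cotangent complex of $[\mathfrak p/P]$ has two terms, both equal to $\mathfrak p^*$. Hence $\pi^!\cong\pi^*$ up to a shift $\langle j\rangle$. The right adjoint of $F_\gamma$ is therefore the functor of the reversed web, up to such a shift.

The companion matrix defines $\kappa:[\mathrm{Spec}\,R_{(n)}/\mathbb G_m]\to\mathfrak X_{(n)}$. This map is flat, because its source is the open locus of cyclic vectors in the tautological bundle. Invariant flags in a cyclic module correspond to factorizations of the characteristic polynomial. So the base change of $\kappa$ to $\mathfrak X_\lambda$ has source $[\mathrm{Spec}\,R_\lambda/\mathbb G_m]$.

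Normalize the grading so that $\kappa^*W=R_\mu$. Flat base change gives $\kappa^*F_\gamma W=M_\gamma$, compatibly with the adjunctions and with $\boxtimes$.

**Proposition 4.3.** *For webs $\gamma,\gamma'$ from $\mu$ to $\lambda$, the groups $\mathrm{Ext}^i(F_{\gamma'}W,F_\gamma W\langle j\rangle)$ vanish for $i\ne0$. For $i=0$, the functor $\kappa^*$ identifies them with the groups of bimodule maps $M_{\gamma'}\to M_\gamma\langle j\rangle$.*

*Proof.* By adjunction, we may assume that $\lambda=\mu$ and that $\gamma'$ is the trivial web.

Let $Y$ be the variety of sequences of flags $(F^0,\dots,F^r)$ of the types in $\gamma$, with consecutive flags compatible and $F^r$ standard. It is a tower of flag bundles. The character $\chi$ applied to $F^0$ defines a line bundle $\mathcal L$ on it. Let $Y_0\subset Y$ be the closed locus $F^0=F^r$.

Prescribing the Schubert cell of each $F^s$ paves $Y$ by affine spaces, and $Y_0$ is a union of cells. Each cell has one torus-fixed point. There the weights tangent to the cell are positive roots, and the normal weights are negative roots. Put
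$$p(q)=\sum_{\text{cells }C\subset Y_0}q^{\operatorname{codim}C}.$$

*Step 1: the fiber at $0$.* The stack $[\mathfrak p/P]$ is the shifted tangent bundle $T[-1]BP$, and $T[-1]$ commutes with derived fiber products. By base change, the derived fiber of $F_\gamma W$ at $0\in\mathfrak p_\mu$ is
$$V=\bigoplus_jR\Gamma(Y,\Omega^j\otimes\mathcal L)[j]\langle j\rangle.$$

Compute this by local cohomology along the cells. A cell $C$ of codimension $e$, with normal space $\mathfrak n$, contributes only to $H^e(\Omega^j\otimes\mathcal L)$. Its contribution has the weights of
$$\mathcal O(C)\otimes\mathrm{Sym}\,\mathfrak n\otimes\det\mathfrak n\otimes\Lambda^jT^*Y\otimes\mathcal L,$$
where the bundles are evaluated at the fixed point.

The weight of $\mathcal L$ is a permutation of $\chi$, and it equals $\chi$ exactly when $C\subset Y_0$. So all these weights are $\le\chi$ in the dominance order. Equality requires $C\subset Y_0$ and $j=e$, and then occurs once. Thus the $\chi$-weight space of $V$ is free, lies in cohomological degree $0$, and has graded rank $p(q)$.

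*Step 2: the Ext groups.* The complex $F_\gamma W$ has a finite filtration with associated graded $\mathcal O(\mathfrak p_\mu)\otimes V$. Choose a cocharacter which is central in the Levi subgroup $G_\mu$ and positive on the unipotent radical. It has nonpositive weights on $\chi^{-1}V$, on $\mathcal O(\mathfrak p_\mu)$, and on the cobar complex of the unipotent radical. So only the weight-zero parts of these contribute to $P_\mu$-cohomology.

In that part of $\chi^{-1}V$, each torus weight is a nonpositive combination of simple roots of $G_\mu$. The set of these weights is $\mathfrak S_\mu$-invariant, so they are all zero. Since $R\Gamma(G_\mu,\mathcal O(\mathrm{Lie}\,G_\mu))=R_\mu$, we conclude that
$$E=\bigoplus_j\mathrm{Ext}^*(W\langle j\rangle,F_\gamma W)$$
lies in cohomological degree $0$ and is free over $R_\mu$ of graded rank $p(q)$. The same holds over $\mathbb F_\ell$ for each prime $\ell$.

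*Step 3: comparison.* Over the regular semisimple locus, $F_\gamma W$ is a vector bundle and $\kappa$ is faithfully flat. So $\kappa^*:E\to M_\gamma$ is injective after inverting the discriminant, also modulo each prime. By freeness it is injective, and injective modulo each prime. Its image is therefore a saturated subgroup.

Let $E'\subset M_\gamma$ be the subgroup on which the left and right $R_\mu$-actions agree. This is the group of bimodule maps $R_\mu\to M_\gamma$.

At a regular semisimple $\xi$, the fiber of $F_\gamma W$ is a sum of lines indexed by the $\xi$-stable sequences of flags. The centralizer of $\xi$ acts on such a line by $\chi$ only when $F^0=F^r$. On these lines the two $R_\mu$-actions agree. Hence $\kappa^*E\subset E'$.

Finally, $M_\gamma\otimes\mathbb Q=H^*_{P_\mu}(Y(\mathbb C);\mathbb Q)$. By localization, $E'\otimes\mathbb Q$ consists of the classes vanishing at the fixed points outside $Y_0$. By the paving, this is $H^*_{P_\mu}(Y,Y\setminus Y_0;\mathbb Q)$, which is free of graded rank $p(q)$. Thus $\kappa^*E$ is saturated and has the same rank as $E'$ in each degree. So $\kappa^*E=E'$. ∎

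Define $\mathcal H_\lambda\subset\mathcal C_\lambda$ to consist of the objects whose reductions are finite sums of objects $F_\gamma W\langle j\rangle$. Proposition 4.3 and Lemma 2.1 show that its mapping spectra are free and that $h\mathcal H_\lambda=\mathrm{SB}_\lambda$. This proves Theorem B. ∎

We also write $W$ for its lift.

Let $s:\mathcal H_\lambda\to\mathcal H_\nu$ be a split functor. On homotopy categories it has a right adjoint. Lifting the values and the counit of that adjoint gives maps of free mapping spectra which are isomorphisms on $\pi_0$. So $s$ has a right adjoint $s^R$, the *merge functor*. In the same way, $s^R$ has a right adjoint $s^{RR}$.

Merges at disjoint positions commute, because the splits do. Beck–Chevalley maps between these functors are equivalences whenever they are so on Soergel bimodules. In particular, $s$, $s^R$ and $s^{RR}$, together with their units and counits, commute with merges at other positions and with $\boxtimes$.

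## 5. The $\mathfrak{sl}_N$ functional

Fix $N$ and an *offset* $c\ge0$, which is $0$ unless stated otherwise. Take $n=mN$ and $\mu=(N,\dots,N)$. Let $\chi$ have exponent $-(c+k-1)N$ on the $k$th block. Call a web *bad* if one of its compositions has a part greater than $N$.

Let $X_{\mathbb Z}\in\mathrm{Perf}(\mathfrak X_\mu)$ be the skyscraper at $0$, twisted by $\chi$. The Koszul resolution gives $\mathrm{Hom}(X_{\mathbb Z},X_{\mathbb Z})=\mathbb Z$, since its higher terms are generated in positive polynomial degree. So $X_{\mathbb Z}$ has a unique lift $X\in\mathcal C_\mu$. Define a contravariant exact functor to finite graded spectra by
$$\Phi(M)=\big(\mathrm{Hom}(M,X\langle j\rangle)\big)_{j\in\mathbb Z}.$$

**Proposition 5.1.** *$\Phi(W)=\mathbb S$, in degree $j=0$, and $\Phi$ vanishes on bad webs.*

*Proof.* It suffices to work over $\mathbb Z$. The first claim is $R\Gamma(P_\mu,\mathbb Z)=\mathbb Z$. For the second, by adjunction it suffices to show that $F_\gamma X=0$ when $\gamma$ ends at a composition with a part greater than $N$.

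Put $\sigma=(cN+1,\dots,cN+n)$. Call a complex *small* if every weight $\alpha$ of its cohomology satisfies $\alpha+\sigma\in[1,N]^n$. The object $X$ is small. We show that merges and splits preserve smallness.

On underlying modules, a merge is derived induction to $P_\lambda$. After restriction to $B$, this is a composite of derived inductions to minimal parabolics [J, II.14]. For a simple reflection $w$, such an induction turns a weight $\alpha$ into weights $\alpha'$ with $\alpha'+\sigma$ on the segment from $\alpha+\sigma$ to $w(\alpha+\sigma)$. The box $[1,N]^n$ is convex and symmetric, so smallness is preserved.

A split sends $M$ to a complex filtered by shifts of $M\otimes\Lambda^j(\mathfrak p_\lambda/\mathfrak p_\nu)^*$. A weight $\beta$ of the exterior power is a sum of distinct positive roots of the Levi subgroup of $P_\lambda$. So $\beta+\sigma$ lies in the convex hull of $\mathfrak S_\lambda\sigma$. The weights of $M$ are $\mathfrak S_\lambda$-invariant. For each such weight $\alpha$ and each $w\in\mathfrak S_\lambda$, the point
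$$\alpha+w\sigma=w(w^{-1}\alpha+\sigma)$$
therefore lies in the box. By convexity, so does $\alpha+\beta+\sigma$.

A nonzero $P_\lambda$-module has a weight $\alpha$ that is weakly increasing on each block. Then $\alpha+\sigma$ is strictly increasing on each block. If the module is small, each block has at most $N$ entries. ∎

Let $\mathcal Q_\lambda$ be the Verdier quotient of $\mathrm{Perf}(\mathcal H_\lambda)$ by the bad webs. The functors $s,s^R,s^{RR},\boxtimes$ and $\Phi$ descend to these quotients.

For webs $M,M'$, the mapping spectrum in $\mathcal Q_\lambda$ is the cofiber of
$$\mathrm{Hom}(-,M')\otimes_{\mathrm{bad}}\mathrm{Hom}(M,-)\to\mathrm{Hom}(M,M').$$
It is thus connective. Its $\pi_0$ is the morphism group in $\mathrm{SB}^N_\lambda$, the quotient of $\mathrm{SB}_\lambda$ by the maps that factor through sums of bad webs. Section 2 now gives a weight complex functor
$$t:\mathcal Q_\lambda\to\mathrm{Perf}(\mathrm{SB}_\lambda^N).$$

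## 6. The link invariant

### 6.1. The integral theory

Consider colored oriented tangles in the lower half-space, with endpoints on a line in the boundary. Record an upward endpoint of color $\Lambda^a$ as a part $a$, and a downward one as a part $N-a$. Parts equal to $N$ are *empty sites*. The boundary is then described by a composition $\lambda$ of $mN$. We take $m$ large.

Slice a diagram of a tangle $\tau$. Replace cups by splits of empty sites, caps by merges, and crossings by Rickard complexes. A strand passes an empty site by crossing an edge of thickness $N$. Here and below we suppress the standard shifts in homological and quantum degree. We use these known results.

* **(F1)** The resulting complex $[\tau]\in K^b(\mathrm{SB}^N_\lambda)$ depends, up to isomorphism, only on $\lambda$ and the isotopy class of $\tau$.
* **(F2)** Rickard complexes are invertible, and satisfy the fork-slide and fork-twist relations.
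* **(F3)** In $\mathrm{SB}^N_\mu$, every web is a sum of shifts of the trivial web $W$. The additive functor sending $W$ to $\mathbb Z$, and its endomorphisms of positive degree to zero, sends the complex of a link diagram to its Khovanov–Rozansky complex.

These are proved for foams over $\mathbb Z$ in [QR], following [C]; see also [ETW, Theorem 3.5]. They transfer along the 2-functor from foams to singular Soergel bimodules [We, KRW], which is given by integral formulas.

By (F3) and Proposition 5.1, $\Phi$ sends each closed web to a free spectrum whose cohomology is its $\mathfrak{sl}_N$ state space. Consequently, for $M\in\mathcal Q_\mu$,
$$C^*(\Phi(M);\mathbb Z)\ \text{ is the image of } t(M)\text{ under the functor in (F3).}\tag{6.1}$$

The functor $\boxtimes$ takes the models with parameters $(m,c)$ and $(m',c+m)$ to the model with parameters $(m+m',c)$. The Koszul resolution and Hurewicz give $\mathrm{Hom}(X\boxtimes X,X)=\mathbb S$. A generator defines a natural map
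$$\Phi(M)\wedge\Phi(M')\to\Phi(M\boxtimes M').\tag{6.2}$$
It is an equivalence for $M=W$ and $M'=W$. By (F3), shifts of $W$ generate $\mathcal Q_\mu$, so it is always an equivalence.

In particular, the *stabilization* $M\mapsto M\boxtimes W$, which adds empty sites on the right, preserves $\Phi$. Equivalences below are allowed to hold after stabilization.

### 6.2. Invariance

Call a tangle *trivial* if it is isotopic to a braid applied to a collection of cups.

**Lemma 6.1.** *For a trivial tangle $\tau$, there is an object $\langle\tau\rangle\in\mathcal Q_\lambda$ with $t\langle\tau\rangle\cong[\tau]$. It is unique up to equivalence.*

*Proof.* Write $[\tau]=TA$, where $A$ is a web and $T$ is a product of Rickard complexes. The reduction of $\mathcal Q_\lambda$ is the Verdier quotient of $\mathrm{Perf}(\mathrm{SB}_\lambda)$ by bad webs. So $T$ and its adjoint act on these reductions. The unit and counit become isomorphisms under $t$, by (F2). Since $t$ is conservative, $T$ is an equivalence.

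Hence $TA\in(\mathcal Q_\lambda)_{\mathbb Z}$ has the same endomorphisms as $A$, and these are connective. By Lemma 2.1, $TA$ has a unique lift.

Now suppose $t(M)\cong[\tau]$. Then $t(T^{-1}M_{\mathbb Z})\cong A$, so $T^{-1}M_{\mathbb Z}\simeq A$ by Section 2. Thus $M$ is that lift. ∎

A *bridge presentation* of a tangle $\tau$ is a trivial tangle $\tau'$, with additional adjacent pairs of endpoints at some empty sites, such that capping these pairs gives $\tau$. Write $D$ for the corresponding composite of merge functors.

Equivalently, choose disjoint bands from $\tau$ to those sites, pull $\tau$ up along them, and cut, in such a way that the result is trivial. Bridge presentations exist, using any sufficiently large prescribed set of empty sites: pull up every local maximum, and move the new endpoints by a braid.

**Proposition 6.2.** *The object $D\langle\tau'\rangle$ depends, up to equivalence after stabilization, only on the isotopy class of $\tau$.*

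*Proof.* Take two presentations $(\tau_1,D_1)$ and $(\tau_2,D_2)$. By comparing each with a third, we may assume that they use disjoint sets of sites.

Regard both as systems of bands attached to the same $\tau$. Shrink the bands toward their core arcs and use general position to make the systems disjoint. Cut along both. Then choose a bridge presentation $(\tau_3,D_3)$ of the resulting tangle, at further sites.

Capping the second and third sets of endpoints of $\tau_3$ gives $\tau_1$. Capping the first and third gives $\tau_2$. By (F1) and Lemma 6.1,
$$D_2D_3\langle\tau_3\rangle\simeq\langle\tau_1\rangle,\qquad D_1D_3\langle\tau_3\rangle\simeq\langle\tau_2\rangle.$$
Merges at disjoint sites commute, so
$$D_1\langle\tau_1\rangle\simeq D_1D_2D_3\langle\tau_3\rangle\simeq D_2\langle\tau_2\rangle.\qquad∎$$

Write $\langle\tau\rangle$ for this object. Its weight complex is $[\tau]$. For a link $L$, define
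$$\mathcal X_N(L)=\Phi\langle L\rangle.$$

**Proof of Theorem A (1)–(3).** Part (1) follows from Proposition 6.2, and part (2) from (6.1).

For (3), place bridge presentations of $L$ and $L'$ side by side. Lemma 6.1 gives $\langle L\sqcup L'\rangle\simeq\langle L\rangle\boxtimes\langle L'\rangle$. By (6.2), the spectrum of the union is the smash product of $\mathcal X_N(L)$ with the spectrum of $L'$ computed at offset $m$. Taking $L$ empty shows that the offset does not affect the latter spectrum. ∎

**Proof of Theorem A (4).** Assign a functor to each slice of an uncolored diagram. Cups and caps give splits and merges. Passing an empty site gives a split followed by a merge. The two upward crossings give
$$\mathrm{cofib}(ss^R\to\mathrm{id})\qquad\text{and}\qquad\mathrm{fib}(\mathrm{id}\to s^{RR}s^R),$$
where $s$ is the split $(2)\to(1,1)$. Under $t$ these are the two uncolored Rickard complexes. All of these functors commute with stabilization and with merges at other sites.

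We claim that $F\langle\tau\rangle\simeq\langle F\tau\rangle$ for each slice $F$. Choose a bridge presentation $(\tau',D)$ at sites not involved in $F$. If $F$ is a cap, then $(\tau',FD)$ is a bridge presentation of $F\tau$, and the claim follows. Otherwise $F\tau'$ is trivial, and Lemma 6.1 gives
$$FD\langle\tau'\rangle\simeq DF\langle\tau'\rangle\simeq D\langle F\tau'\rangle.$$

Thus applying all the slices to $W$ gives $\langle L\rangle$. Each crossing functor is a shifted cofiber of a natural transformation. These transformations compose to a coherent cube of closed webs. Applying $\Phi$ gives the required cube of free spectra. ∎

## 7. Steenrod squares

**Lemma 7.1.** *For each $N\ge2$, there is an uncolored link whose top nonzero cohomology group $H$ contains an element $z$ with $2z=0$ and $z\notin2H$. For $N\ge4$, we can also arrange that all pairwise linking numbers are nonzero and that $z\notin2H+xH$, where $x$ is the dot action on some component.*

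*Proof.* Use crossings of the sign whose complex is [smoothing $\to$ thick edge], with the thick edge in degree $0$.

On $N$ strands, put $R=\mathbb Z[x_1,\dots,x_N]$ and $Z=R\otimes_{R^{\mathfrak S_N}}R$. The complex of the half twist $\Delta$ is equivalent to one in degrees $\le0$ with top term $Z$. This follows by induction on the number of strands $k$: slide the thick edge for $k-1$ strands past the last strand. The resulting crossing of thicknesses $k-1$ and $1$ has as its top term the web through thickness $k$.

Consider a braid $\Delta\beta\Delta$, with all crossings of this sign and with permutation $w$. Filter its complex by the terms of the first factor. The top term $Z$ absorbs the remaining crossings, by fork twisting. Any Soergel bimodule tensored with $Z$ is a sum of shifts of $Z$. Hence the whole complex is equivalent to one in degrees $\le0$ whose terms in degrees $0$ and $-1$ are sums of shifts of $Z$.

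As a complex of bimodules it resolves the twisted bimodule $R_w$. So its last differential is a presentation of $R_w$ over the ring $Z$. The closure of $Z$ has state space $R/(e_1,\dots,e_N)$. The top cohomology of the braid closure is therefore
$$H=R/(e_1,\dots,e_N,\ x_i-x_{w(i)}).$$
All pairwise linking numbers of this closure are nonzero.

*Even $N$.* Let $w$ be a product of $N/2$ disjoint transpositions, with one variable $y_i$ for each. In polynomial degree one, the only relation is $2\sum y_i=0$. Take $z=\sum y_i$ and $x=y_1$.

*Odd $N\ge5$.* Use $(N-1)/2$ transpositions and a fixed point, whose variable is $x$. Let $f_k=e_k(y_1,y_2,\dots)$. The relations are the coefficients of positive powers of $T$ in $(1+xT)\prod(1+y_iT)^2$. Through degree three they are equivalent to
$$x=-2f_1,\qquad 2f_2=3f_1^2,\qquad 2(f_3-f_1f_2-f_1^3)=0.$$
Take $z=f_3-f_1f_2-f_1^3$. Modulo $2$ these relations become $x=f_1^2=0$. There are at least two variables $y_i$, so $z$ is not divisible by $f_1^2$ modulo $2$.

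*The case $N=3$.* Take four circles, joined pairwise by antiparallel clasps along a planar $K_4$. Gaussian elimination reduces each clasp to a complex whose last differential is a saddle [Kr]. For $N=3$ this uses only the digon and square decompositions, which hold integrally. So
$$H=\mathbb Z[x_1,\dots,x_4]/(x_i^3,\ x_i^2+x_ix_j+x_j^2\ \ (i\ne j)).$$
In degree three, put $a_{ij}=x_i^2x_j$ and eliminate the square-free monomials. The remaining relations are $a_{ij}=-a_{ji}$ and
$$a_{ij}-a_{jk}=a_{jk}-a_{ki}=a_{ki}-a_{ij}.$$
After inverting $3$, the latter say that $a_{ij}=a_{jk}$ for distinct $i,j,k$. Then all the generators are equal, and $a_{12}=a_{23}=a_{34}=a_{42}=a_{21}=-a_{12}$. The localized group is $\mathbb Z/2$, which gives $z$. ∎

**Proof of Theorem A (5).** We first follow the product argument of [LLS]. Take $L$ and $z$ from Lemma 7.1. There is a mod $2$ class $u$ with $\mathrm{Sq}^1u=\bar z\ne0$. Since $z$ lies in the top degree, $\mathrm{Sq}^iu=0$ for $i>1$. On the split union of $k$ copies of $L$, (6.2) and the Cartan formula give
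$$\mathrm{Sq}^k(u^{\otimes k})=\bar z^{\otimes k}\ne0.$$

For $N\ge4$, join consecutive copies by a single crossing between the components carrying $x$. Use the sign whose complex is [thick edge $\to$ smoothing]. The result is a connected sum $L^{\#k}$, which is non-split by its linking numbers. The face of the cube where the new crossings are smoothed gives a map
$$\mathcal X_N(L^{\#k})\to\mathcal X_N(L)^{\wedge k}.$$

Let $C$ be the complex of $L$ and let $A=\mathbb Z[x]/x^N$. On cochains this map is the projection
$$C\otimes_{\mathbb Z}\cdots\otimes_{\mathbb Z}C\to C\otimes_A\cdots\otimes_AC.$$
Indeed, a resolution cut open at the marked strand is a sum of copies of an arc. So it suffices to check this on two circles, where the map from the thick edge is the inclusion of the ideal $(x-x')\subset A\otimes A$.

The complex $C$ is termwise free over $A$, so the top cohomology of the target is $H\otimes_A\cdots\otimes_AH$. Since $z\notin2H+xH$, the class $\bar z^{\otimes k}$ remains nonzero there modulo $2$. By naturality, $\mathrm{Sq}^k$ is nonzero on $\mathcal X_N(L^{\#k})$. ∎
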